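\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{rem}[teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\sg}[1]{\langle #1\rangle}

\begin{document}

\title{Nash modification resolves normal toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Duarte showed that iterated Nash modification uniformizes a toric surface along every valuation that does not have irrational slope. We remove this restriction for normal toric surfaces: all of them are resolved by iterated Nash modification, with no intermediate normalization. The number of steps is at most quadratic, and this order is optimal. For arbitrary toric surfaces we replace Duarte's exponential bound on the number of steps by a quasi-polynomial one, whose exponent is asymptotically optimal, and we extend his theorem to an explicit residual set of irrational slopes. We also show that, without normality, the exceptional slopes can form a set of positive Hausdorff dimension.
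\end{abstract}

\maketitle

\section*{\large Introduction}

This paper is about the behavior of a complex toric surface under repeated Nash modification. When each modification is followed by normalization, the process resolves normal toric surfaces by a theorem of Gonzalez-Sprinberg (\cite{GS}), made effective in \cite{GM}, and it resolves all surfaces by a theorem of Spivakovsky (\cite{Sp}). Much less is known without normalization. Rebassoo (\cite{R}) treated the toric surfaces whose semigroup has three generators. Duarte and Snoussi (\cite{DS}) treated the normal toric surfaces whose generators lie on one or two segments, as well as one further family, and left the general normal case open. Castillo, Duarte, Leyton-\'Alvarez and Liendo found counterexamples in dimension at least three (\cite{C1}, \cite{C2}), while all the toric surfaces they tested by computer were resolved (\cite{C3}).

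Our starting point is the following result of Duarte (\cite{D}; see \cite{GT} for a related result in any dimension). Let $X$ be the affine toric surface given by a finite set $\xi\subset\Z^2$ that generates the group $\Z^2$ and lies in an open half-plane. Let $\nu$ be a valuation of $\C(x_1,x_2)$ centered on $X$. Say that $\nu$ has \emph{irrational slope} $\lambda$ if $\nu(x_2)=\lambda\nu(x_1)\neq0$ with $\lambda\in\R\setminus\Q$. Duarte's theorem is that finitely many Nash modifications uniformize $X$ along $\nu$, provided $\nu$ does not have irrational slope. The proof follows the charts chosen by an integral linear form $L$. If $L(x,y)=y$ and $\xi\subset[-V,V]\times[0,U]$, it bounds the number of steps by $2U+2^{U-1}V$.

Our main result is that no hypothesis on $\nu$ is needed when $X$ is normal. In that case the minimal generators of the semigroup satisfy relations $\gamma_{i-1}+\gamma_{i+1}=k_i\gamma_i$ with $k_i\geq2$.

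\begin{teo}\label{t normal}
Let $X$ be a singular normal affine toric surface and let $k=\max k_i$. Then $X$ is resolved by at most $Ck^2$ Nash modifications, where $C$ is an absolute constant. For $k$ even, the surface $\{xy=z^k\}$ needs at least $k^2/48-O(k)$ of them.
\end{teo}

Nash modification is local in the analytic topology. Therefore its iteration resolves every normal toric surface, and every complex surface with only cyclic quotient singularities.

For toric surfaces that need not be normal, we improve both the bound and the range of valuations in Duarte's theorem. Logarithms are in base 2.

\begin{teo}\label{t general}
Let $X$ be the affine toric surface given by $\xi$.
\begin{itemize}
\item[(1)] Let $U,V\geq2$ be integers with $\xi\subset[-V,V]\times[0,U]$. The charts chosen by $L(x,y)=y$ are non-singular after at most
$$V\cdot U^{\frac12\log U+C}$$
steps, where $C$ is an absolute constant. For all $V$ and all large $U$, some such $\xi$ needs $V\cdot U^{\frac12\log U-O(\log\log U)}$ steps.
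\item[(2)] Let $\nu$ be centered on $X$. If $\nu$ has irrational slope $\lambda$, assume that for some $c>\frac12$ there are infinitely many fractions $p/q$ with $|\lambda-p/q|<q^{-c\log q}$. Then finitely many Nash modifications uniformize $X$ along $\nu$.
\end{itemize}
\end{teo}

The slopes allowed in (2) form a residual subset of $\R$ that does not depend on $X$. Our last result shows that a large set of slopes does have to be excluded in (2), and hence that normality is needed in theorem \ref{t normal}.

\begin{teo}\label{t dim}
There is a toric surface in $\C^4$ for which the slopes of the valuations that are never uniformized form a set of positive Hausdorff dimension.
\end{teo}

We do not know whether this set always has Lebesgue measure zero.

The idea of reducing normal surfaces to semigroups with three generators comes from \cite{DS}, where the reduction takes one step. In general it takes many, and we follow it by means of a class of semigroups that the algorithm preserves. On this class the algorithm is close to Cassaigne's continued fraction algorithm (\cite{CLL}), and we control it with a sup norm, in the spirit of \cite{AD}.

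\section{\large The algorithm}

Here we recall the combinatorial form of the Nash modification and compute it in a few situations that will recur.

We write $\N=\{0,1,\ldots\}$, and $\sg{\xi}$ for the semigroup with zero generated by $\xi$. We write $\gamma\parallel\delta$ if $\det(\gamma\ \delta)=0$. A finitely generated semigroup $\Gamma\subset\Z^2$ is \emph{pointed} if some linear form is positive on $\Gamma\setminus\{0\}$. Our semigroups generate the group $\Z^2$. A pointed one is called \emph{smooth} if it has two generators, which means that $\operatorname{Spec}\C[\Gamma]$ is non-singular.

For $a,b\in\Gamma$ with $a\nparallel b$, put
$$\Gamma[a,b]=\sg{\,a,\ b,\ \gamma-a\ (\gamma\in\Gamma,\ \gamma\nparallel b),\ \gamma-b\ (\gamma\in\Gamma,\ \gamma\nparallel a)\,}.$$
This semigroup contains $\Gamma$ and increases with $\Gamma$. It is enough to let $\gamma$ run through any set of generators of $\Gamma$, because a sum that lies off a line through the origin has a term off that line.

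We use the following theorem (\cite{GM}, Section 4; \cite{GT}, Propositions 32 and 60). \emph{If $\Gamma$ is pointed, the Nash modification of $\operatorname{Spec}\C[\Gamma]$ is covered by the affine charts $\operatorname{Spec}\C[\Gamma[a,b]]$ for which $\Gamma[a,b]$ is pointed.}

Passing from $\Gamma$ to $\Gamma[a,b]$ is a \emph{step}. A \emph{branch} is a sequence of steps $\Gamma_0\subset\Gamma_1\subset\cdots$ between pointed semigroups. A finite sequence of steps is a branch as soon as its last term is pointed. The branches chosen by a linear form $L$, in the sense of \cite{D}, are those on which $L\geq0$. By an \emph{order} we mean a total order on $\Z^2$ compatible with addition.

\begin{lem}\label{l order}
Fix an order with $\Gamma\geq0$. Let $a$ be the least nonzero element of $\Gamma$, and $b$ the least one not parallel to $a$. Then $\{a,b\}$ is the only pair such that $\Gamma[a,b]\geq0$.
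\end{lem}
\begin{proof}
Clearly $\Gamma[a,b]\geq0$. Suppose $\Gamma[a',b']\geq0$ with $a'<b'$. Then every $\gamma\nparallel a'$ is at least $b'$, and every other nonzero $\gamma$ is at least $a'$.
\end{proof}

We call $\{a,b\}$ \emph{the pair} of $\Gamma$ and write $\Gamma^+=\Gamma[a,b]$. Thus an order determines a branch. Every finite branch arises in this way, from a linear form of irrational slope that is positive on its last term. If $\Gamma$ is smooth, it is generated by its pair and $\Gamma^+=\Gamma$. Hence a term of a branch is singular whenever the pair changes later on.

\begin{defi}
Let $a\nparallel b$, let $u=b-a$, and let $z_1,\ldots,z_r$ be nonzero. We say that $\Gamma$ has type $(a,b\mid z_1,\ldots,z_r)$ if
$$\{a,b,z_1,\ldots,z_r\}\subset\Gamma\subset\sg{a,\ b,\ z_1+\N u,\ \ldots,\ z_r+\N u}.$$
\end{defi}

\begin{lem}\label{l moves}
Let $\Gamma$ have type $(a,b\mid y,z_1,\ldots,z_r)$, with $r\geq0$, and let $u=b-a$.
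\begin{itemize}
\item[(M1)] $\Gamma[a,b]$ has type $(a,b\mid y^*,z_1^*,\ldots,z_r^*)$, where $z^*=z-b$ if $z\nparallel a$, and $z^*=z-a$ otherwise.
\item[(M2)] If $y\nparallel a$, then $\Gamma[a,y]$ has type $(a,y\mid b-y,z_1^*,\ldots,z_r^*)$, where $z^*=z-y$ if $z\nparallel a$, and $z^*=z-a$ otherwise.
\item[(M3)] If $y\nparallel a$, $y\nparallel u$, $y+u\in\Gamma$ and all $z_i\parallel a$, then $\Gamma[a,y]$ has type $(y,a\mid y+u-a,z_1-a,\ldots,z_r-a)$.
\item[(M4)] If $y+u,y+2u\in\Gamma$ and $y$ is parallel to none of $u,a,z_i$, then
$$\Gamma[y,y+u]=\sg{u,\ y,\ a-y-u,\ z_1-y-u,\ \ldots,\ z_r-y-u}.$$
\end{itemize}
In (M1)--(M3) the new entries are assumed to be nonzero.
\end{lem}
\begin{proof}
The listed vectors belong to the new semigroup by definition. For the upper bounds we apply the step to the generators $a$, $b$, $y+ju$, $z_i+ju$.

For (M1), note that $z+ju-a=z+(j+1)u-b$, and that $z-b$ is not produced when $z\parallel a$.

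For (M2) and (M3), put $w=y-a$. Then $b-y=u-w$ and, for $j\geq1$,
$$y+ju-a=(u+w)+(j-1)u,\qquad z+ju-y=(z-a)+(u-w)+(j-1)u.$$
So $\Gamma[a,y]$ lies in the semigroup generated by $a,y,u-w,u,u+w$, the $z_i-a$, and those $z_i-y=z_i-a-w$ with $z_i\nparallel a$. Both claims follow.

In (M4), every difference is a multiple of $u$, or a listed generator plus a multiple of $u$, with coefficient in $\N$.
\end{proof}

For coprime $P>Q\geq2$, let $n(P,Q)$ be the number of subtractions in which Euclid's algorithm takes $\{P,Q\}$ to $\{1,2\}$. Then $\lfloor P/Q\rfloor\leq n(P,Q)\leq P/Q+Q$.

\begin{lem}\label{l euclid}
Let $\Gamma$ have type $(a,b\mid e)$ with $b+2e=Aa$ and $A\neq0$. A sequence of $n=n(P,Q)$ steps leads to a semigroup of type $(a,x\mid y)$, where $a,x,y$ are pairwise non-parallel, $b,e\in\sg{x,y}$, and
$$Px+Qy=Aa.$$
This semigroup contains $y+(x-a)$. If $P>2Q$ and $A\neq Q$, it also contains $y+2(x-a)$. An additional entry $\mu a$ with $\mu>n$ becomes $(\mu-n)a$.
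\end{lem}
\begin{proof}
Suppose we have type $(a,x\mid y)$ and $px+qy=Aa$ with $p,q>0$. Then $a,x,y$ are pairwise non-parallel. Move (M1) replaces $(p,q)$ by $(p+q,q)$, and (M2) replaces it by $(p+q,p)$. So we can run Euclid's algorithm backwards from $(1,2)$ to $(P,Q)$.

The last step uses $\{a,x\}$ and subtracts $a$ from $y+x$. If $P>2Q$, the last two steps use $\{a,x\}$. They subtract $a$ twice from $y+2x$, since $y-a\nparallel x$ when $A\neq Q$.
\end{proof}

\section{\large A first case: three generators}

The goal of this section is an effective version of Rebassoo's theorem. Fix an order. A \emph{rod} with base $s$, step $u>0$ and length $l\geq1$ is a set $\{s,s+u,\ldots,s+lu\}$. A \emph{scroll} is a semigroup $\Sigma$ given with two generating rods that have the same step $u$ and positive bases $s$, $t$. We put
$$\widehat\Sigma=\sg{s+\N u,\ t+\N u}.$$

\begin{lem}\label{l rod}
Let $s,t,u>0$ with $s\nparallel u$ and $s\nparallel t$. In a step with pair $\{s,s+u\}$, a rod with base $t$, step $u$ and length $l$ produces a rod with base $t-s-u$. Its length is $l$ if $t+lu\parallel s+u$, and $l+1$ otherwise.
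\end{lem}
\begin{proof}
The vector $t+ju-s-u$ is produced by $t+ju$ unless $t+ju\parallel s$. It is also produced by $t+(j-1)u$ unless $t+(j-1)u=\mu(s+u)$ for some $\mu>0$. In the latter case $t+ju=\mu s+(\mu+1)u\nparallel s$. So all $1\leq j\leq l$ occur. The cases $j=0$ and $j=l+1$ are immediate.
\end{proof}

\begin{lem}\label{l scroll}
Let $\Sigma$ be a scroll with step $u$ and non-parallel bases $s<t$, and let $\Sigma\subset\Gamma\subset\widehat\Sigma$. Then $\Gamma$ and $\Sigma$ have the same pair. It is $\{s,t\}$ if $t<s+u$ or $s\parallel u$, and $\{s,s+u\}$ otherwise.
\begin{itemize}
\item[(a)] If the pair is $\{s,t\}$, put $w=t-s$. Then $\Gamma^+=\Sigma^+$ is generated by $s,t,u$, together with $u-w$ if $s\nparallel u$, and $u+w$ if $t\nparallel u$.
\item[(b)] If the pair is $\{s,s+u\}$ and the rod of $s$ has length at least 2, then $\Gamma^+=\Sigma^+=\sg{s,u,t-s-u}$.
\item[(c)] In the remaining case, $\Sigma^+$ is generated by $\{s,s+u\}$ and a rod with base $t-s-u$ and step $u$.
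\end{itemize}
\end{lem}
\begin{proof}
The pair of $\widehat\Sigma$ is as stated and lies in $\Sigma$. Hence $\Sigma^+\subset\Gamma^+\subset\widehat\Sigma^+$.

In (a), the differences coming from $\widehat\Sigma$ are multiples of $u$, the vectors $(u-w)+(j-1)u$ if $s\nparallel u$, and the vectors $(u+w)+(j-1)u$ if $t\nparallel u$, where $j\geq1$. Conversely, $\Sigma^+$ contains $u\mp w$ under these conditions. It also contains $u$. Indeed, $s+u$ produces $u$ unless $s+u=\mu t$ with $\mu>0$, and in that case $t+u=(\mu+1)t-s\nparallel s$ produces $u$.

In (b), $\Sigma^+$ contains $u=(s+2u)-(s+u)$ and $t-s-u$, and all differences coming from $\widehat\Sigma$ lie in $\sg{u,t-s-u}$. Part (c) is lemma \ref{l rod}.
\end{proof}

A \emph{state} is either a scroll or a semigroup given with three positive generators. Its \emph{frame} is $(s,s+u,t)$ for a scroll with bases $s\leq t$, and the triple of generators otherwise. Its \emph{norm} is the largest absolute value of a coefficient in the primitive integer relation among the three vectors of the frame. A scroll is \emph{degenerate} if $s\parallel t$, $s\parallel u$ or $t=s+u$. A triple is degenerate if two of its vectors are parallel.

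\begin{lem}\label{l degenerate}
A degenerate state of norm $D$ becomes smooth in $O(D)$ steps.
\end{lem}
\begin{proof}
If $t=s+u$, one step suffices by (b) and (c).

Let $s\parallel t$ with $s<t$. Then $\sg{s,t,u}^+=\sg{s,t-s,u}$. A scroll with bases $s,t$ has pair $\{s,s+u\}$. Its successor is $\sg{s,t-s,u}$ if the rod of $s$ has length at least 2. Otherwise the successor is a scroll with bases $s,t-s$, since $t+u\nparallel s+u$. So in all these cases Euclid's algorithm is performed on $s,t$, whose ratio is a quotient of integers at most $D$. When $s=t$, one more step suffices.

Finally, if $s\parallel u$, then (a) gives a scroll with parallel bases $s,u$.
\end{proof}

\begin{pro}\label{p three}
A semigroup with three generators and norm $D$ becomes smooth in $O(D^2)$ steps, whatever the order.
\end{pro}
\begin{proof}
Consider a non-degenerate state. Sort its frame as $x<y<z$, let $px+qy+rz=0$ be the relation, and let $d$ be the norm. Then $q,r\neq0$, and the pair is $\{x,y\}$. We claim that
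\begin{align}
|q+r|&<d,\label{e1}\\
|p+q+r|&<d\quad\text{if }z<x+y,\label{e2}\\
|p+q+2r|&<d\quad\text{if }z<2x.\label{e3}
\end{align}
Inequality \eqref{e1} is clear if $qr<0$. If $qr>0$, then $|p|x=|q|y+|r|z>|q+r|x$. For the other two we use
$$(p+q+r)y=p(y-x)-r(z-y),\qquad(p+q+2r)x=-q(y-x)+r(2x-z).$$
The right-hand sides are bounded in absolute value by $d(z-x)<dy$ and by $d(x+y-z)<dx$, respectively.

Except in case (b) of lemma \ref{l scroll}, the next state is a scroll formed by the rod $\{x,y\}$ and a rod with base $z-y$. In case (b) it is $\sg{x,y-x,z-y}$. Since $\{x,y\}$ has length 1, case (b) can only follow a step in which $z-y<x$. We can therefore divide the branch, up to its first degenerate state, into moves of three kinds.
\begin{itemize}
\item[(I)] A step, not of the form (b), with $z\geq x+y$. The new frame is $(x,y,z-y)$, with coefficients $(p,q+r,r)$. Its least vector is still $x$.
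\item[(II)] A step, not of the form (b), with $z<x+y$. The new frame is $(z-y,z-x,x)$, with coefficients $(-q,q+r,p+q+r)$. Its least vector is $z-y$.
\item[(III)] A step as in (II) followed by a step (b); we group these whenever they occur. Here $z<2x$. The new frame is $(z-y,y-x,2x-z)$, with coefficients $(p+q+2r,\ p+2q+2r,\ p+q+r)$.
\end{itemize}
By \eqref{e1} and \eqref{e2}, moves (I) and (II) do not increase the norm. Move (III) decreases it: use \eqref{e3} for the first coefficient, \eqref{e1} applied to the intermediate state for the second, and \eqref{e2} for the third.

After a move (II) from norm $d$, only the least vector can have coefficient $\pm d$. This remains true after moves (I). The next move (II) or (III) then makes the norm less than $d$. So there are at most $2D$ moves of kinds (II) and (III).

During a run of moves (I), the number $|q|+|r|\leq2D$ decreases as long as $q$ and $r$ keep opposite signs. Once they have the same sign they keep it, and $|q|+|r|$ increases. So each run has length $O(D)$. After $O(D^2)$ steps we thus reach a degenerate state of norm at most $D$, and lemma \ref{l degenerate} applies.
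\end{proof}

\section{\large Normal surfaces}

Let $\Gamma$ be the semigroup of a singular normal affine toric surface. Its minimal generators $\gamma_1,\ldots,\gamma_r$ are pairwise non-parallel, consecutive ones form bases of $\Z^2$, and $\gamma_{j-1}+\gamma_{j+1}=k_j\gamma_j$ with $2\leq k_j\leq k$ (\cite{CLS}, Section 10.2). Equivalently,
\begin{equation}\label{e convex}
\gamma_{j+1}-\gamma_j=(\gamma_j-\gamma_{j-1})+(k_j-2)\gamma_j.
\end{equation}
Fix an order with $\Gamma\geq0$, and let $\Gamma_n$ be its branch. We will show that:
\begin{itemize}
\item[(1)] at most four of the generators matter;
\item[(2)] the branch eventually joins that of a semigroup with three generators.
\end{itemize}

By \eqref{e convex} the differences $\gamma_{j+1}-\gamma_j$ are non-decreasing. So the two least generators are consecutive, as is also shown in \cite{At}. Reversing the numbering if necessary, they are $a=\gamma_i<b=\gamma_{i+1}$. Put $u=b-a$ and, when these generators exist,
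$$c=\gamma_{i-1}=ma-b,\qquad d=\gamma_{i+2}=lb-a,\qquad 2\leq m,l\leq k.$$

\begin{lem}\label{l four}
$\Gamma^+=\sg{a,b,c,d}^+$.
\end{lem}
\begin{proof}
The right-hand side contains $d$ and $d-b$. By \eqref{e convex} and induction, it contains $\gamma_j$ and $\gamma_j-\gamma_{j-1}$ for all $j\geq i+2$. So it contains $\gamma_j-d$, and hence $\gamma_j-a$ and $\gamma_j-b$. The same argument applies to $j\leq i-1$.
\end{proof}

\begin{pro}\label{p normal}
$\Gamma_n$ is smooth for some $n=O(k^2)$.
\end{pro}
\begin{proof}
If $c$ or $d$ does not exist, apply lemma \ref{l four} and proposition \ref{p three}. Otherwise let $\Sigma_n$ be the branch of $\sg{a,b,c}$. By proposition \ref{p three}, it becomes smooth at some time $N=O(k^2)$.

Suppose that the first $n$ steps of $\Gamma$ use the pair $\{a,b\}$, where $1\leq n\leq l-1$. By lemma \ref{l rod}, $\Sigma_n$ is the scroll formed by $\{a,b\}$ and a rod with base
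$$c_n=ma-(n+1)b\nparallel a.$$
This rod has length at least 2 if $n\geq2$, because $c-a\nparallel b$. Likewise, $\Gamma_n$ is generated by $\Sigma_n$ and a third rod, with base $d-nb=(l-1-n)b+u$.

If this goes on until $n=l-1$, then $u\in\Gamma_n$ and so $\Gamma_n=\sg{a,u,c_n}$. Here $c_n=(m-l)a-lu$. The norm is at most $k$, and proposition \ref{p three} finishes the proof.

Otherwise, let $n\leq l-2$ be the first time at which the pair of $\Gamma_n$ is not $\{a,b\}$. The third rod lies in $a+\sg{a,u}$, so $\Sigma_n\subset\Gamma_n\subset\widehat\Sigma_n$. In cases (a) and (b) of lemma \ref{l scroll} we get $\Gamma_{n+1}=\Sigma_{n+1}$, and we are done. In case (c) the pair is the rod of $c_n$, which then has length 1. So $n=1$, and the pair consists of
$$s=ma-2b,\qquad s+u=(m-1)a-b.$$

Suppose that this pair is used $j\geq1$ times in a row, and put $t_j=a-j(s+u)$. The coefficient of $b$ in $t_j$ is positive, whereas it is negative in $s$ and $s+u$. Hence the positive vector $t_j$ is not parallel to $s$ and does not lie in $\sg{s,s+u}$. By lemma \ref{l rod} and induction, $\Sigma_{1+j}$ is the scroll formed by $\{s,s+u\}$ and a rod with base $t_j$. That rod has length at least 2, because $b\nparallel s+u$. The remaining generators of $\Gamma_{1+j}$ lie in
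$$t_j+\sg{a,u}\subset t_j+\sg{s,t_j,u}.$$
Therefore $\Sigma_{1+j}\subset\Gamma_{1+j}\subset\widehat\Sigma_{1+j}$.

As long as its pair is $\{s,s+u\}$, the scroll $\Sigma_{1+j}$ is not smooth, since it contains $t_j$. So the pair changes for some $j\leq N$. At that moment we are in case (a) or (b) of lemma \ref{l scroll}, and the two branches coincide from the next step on.
\end{proof}

\begin{proof}[Proof of theorem \ref{t normal}]
Every finite branch comes from an order, so the upper bound is proposition \ref{p normal}.

The surface $\{xy=z^k\}$ has semigroup $\sg{a,b,c}$ with $b+c=ka$. Say that a semigroup has \emph{form} $A$ if it has type $(a,b\mid e)$ for some vectors with $b+2e=Aa$. For $A\geq2$ it is then pointed, since it lies in the cone spanned by the independent vectors $b-a$ and $e$. One move (M1) takes $\sg{a,b,c}$ to form $k$.

Start from form $A$, with $A\geq12$ even. Apply lemma \ref{l euclid} with $(P,Q)=(A-3,4)$, and put $u=x-a$. Then $4y=3a-Pu$, so (M4) applies. It gives $\sg{u,y,x'}$, where $x'=a-y-u$ satisfies $3x'=y+(A-6)u$. This semigroup has type $(u,x'\mid y)$. Moves (M1) and (M2) take it to type $(u,y-x'\mid2x'-y)$, which is form $A-6$.

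This took at least $A/4$ steps, and the pair changed at the last one. Summing over $A=k,k-6,k-12,\ldots$ gives a branch with $k^2/48-O(k)$ singular terms.
\end{proof}

\section{\large Counting steps}

We now drop normality and prove part (1) of theorem \ref{t general}. Let $L(x,y)=y$, $T(x,y)=x$, and $\xi\subset[-V,V]\times[0,U]$. The letter $C$ stands for various absolute constants.

A branch with $L\geq0$ meets at most one half of the horizontal axis. After a reflection, it is the branch of the lexicographic order given by $L$ and then $T$. We continue it indefinitely. Let $a_n<b_n$ be the pair of $\Gamma_n$. Put $\xi_0=\xi$, and let $\xi_{n+1}$ consist of $a_n$, $b_n$ and the nonzero differences produced by $\xi_n$. Define
$$\alpha_n=L(a_n),\quad\beta_n=L(b_n),\quad\tau_n=\max(|T(a_n)|,|T(b_n)|),\quad S_n=V+\sum_{k<n}\tau_k.$$
The sequences $\alpha_n\leq\beta_n$ are non-increasing. On $\xi_n$ we have $0\leq L\leq U$ and $|T|\leq S_n$.

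Let $n_0$ be the first time at which $\alpha_n=0$ or $\Gamma_n$ is smooth, and let $n_1=n_0+U$. The next lemma follows the scheme of \cite{D}, Sections 2--4.

\begin{lem}\label{l scheme}
We have $n_0\leq2U$, and $\Gamma_n$ is smooth for $n=n_1+S_{n_1}+U$.
\end{lem}
\begin{proof}
For $n<n_0$, the maximum of $L$ on $\xi_n$ decreases at each step until it equals $\beta_n$. At that time either $\alpha_{n+1}=0$, or $\xi_n\setminus\{b_n\}$ lies on the line $\R a_n$. In the second case the algorithm subtracts the least point on that line from the others, and it ends within $U$ steps. So $n_0\leq2U$.

Assume $\alpha_{n_0}=0$. For $n\geq n_0$, let $\mu_n$ be the least $\mu$ such that the points of $\xi_n$ with $L\leq\mu$ generate the group $\Z^2$. Then $\beta_n\leq\mu_n$ and $\mu_{n+1}\leq\max(\beta_n,\mu_n-\beta_n)$. So $\mu_n=\beta_n$ for some $n<n_1$. This forces $\beta_n=1$, and the points of $\xi_{n+1}$ on the axis then generate the group $\Z\times\{0\}$.

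At each later step, replace such a set of points by $a_n$ and their nonzero differences with $a_n$. The largest point decreases until $a_n=(1,0)$. This takes at most $S_{n_1}$ steps.

Now $a=(1,0)$ and $L(b)=1$. The generators outside $\sg{a,b}$ are of the form $y_i=h_ib-t_ia$, with $t_i\geq1$ and $2\leq h_i\leq U$. The next $g=\min h_i-1$ steps are moves (M1). They lead to $\sg{a,b-a,y_i-gb}$, so the largest value of $L$ on the generators has dropped by $g$. Hence $U$ more steps suffice.
\end{proof}

It remains to estimate $S_{n_1}$. A \emph{block} is a maximal interval of time on which both the line $\ell=\R a_n$ and the class of $b_n$ modulo $\ell$ are constant.

\begin{lem}\label{l blocks}
There are $O(\log U)$ blocks. Let $[m,n]$ lie in a block, let $N=n-m+1$, and let $\gamma\in\Gamma_m$.
\begin{itemize}
\item[(i)] If $L(\gamma)<N\beta_n$, then $\gamma=b_m+\cdots+b_{m+p-1}+\gamma'$, with $0\leq p<N$ and $\gamma'\in\ell\cap\Gamma_{m+p}$.
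\item[(ii)] If the pair is $\{a,b\}$ throughout $[m,n]$ and $L(\gamma)<N\alpha_n$, then $\gamma\in\sg{a,b}$.
\end{itemize}
\end{lem}
\begin{proof}
Suppose a block ends at time $k$. If $a_{k+1}\parallel a_k$, then $b_{k+1}$ and $b_k-b_{k+1}$ both lie in $\Gamma_{k+2}$, and neither is parallel to $a_k$. If $a_{k+1}\nparallel a_k$, then $b_{k+1}\leq a_k<b_k$, and so $b_k$ is a sum of two nonzero elements of $\Gamma_{k+2}$. In both cases
$$\alpha_{k+2}+\beta_{k+2}\leq\alpha_k+\beta_k/2\leq\tfrac34(\alpha_k+\beta_k).$$
This bounds the number of blocks.

In (i), each step subtracts $b_k$ from our element until it lies on $\ell$. In (ii), each step subtracts $a$ or $b$ until it is zero. Since $L\geq0$ on the branch, neither can happen $N$ times.
\end{proof}

The point of the next two lemmas is that, in a long block, the pair is controlled by much earlier pairs.

\begin{lem}\label{l poly}
$S_{n_0}\leq VU^C$.
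\end{lem}
\begin{proof}
Put $\alpha_{-1}=\beta_{-1}=U$, $\pi_k=\alpha_k\beta_k$ and $Z_m=\max_{i\leq m}S_i\pi_{i-1}^4$. Let $[m,n]$ be an initial part of a block, with $n<n_0$. We will show that $S_{n+1}\pi_n^4\leq21Z_m$. This is enough, since $Z_0=VU^8$ and there are $O(\log U)$ blocks.

Write $\alpha=\alpha_n$, $\beta=\beta_n$, $N=n-m+1$ and $r_i=\pi_{i-1}/\pi_n$. Let $e\leq m$ be the first time with $a_e\in\ell$. Then $\alpha_{e-1}\geq\beta$. Hence
$$r_i\geq\beta_{i-1}/\alpha\quad(i\leq e),\qquad r_j\geq\beta_{j-1}/\beta\quad(j\leq m).$$
If the pair changes between times $k$ and $k+1$ of the block, then $a_k-a_{k+1}$ or $b_k-b_{k+1}$ is a nonzero element of $\Gamma_{k+2}$. So $\alpha_k+\beta_k$ drops by at least $\alpha$, provided $k+2\leq n$. Thus $[m,n]$ splits into at most $2\beta_m/\alpha+2\leq4r_e$ intervals with constant pair. Let the longest have length $N'$ and pair $a<b$. Its semigroups are singular, so (ii) gives $N'\alpha\leq U$.

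Let $i$ be the least index in $[0,e]$ with $\beta_i<N'\alpha$, or $i=e$ if there is none. Then $N'\alpha\leq\beta_{i-1}$, so $N\leq4r_i^2$. Let $\theta=T(a)/L(a)$. We claim that
$$|\theta|\beta_i\leq2r_i^2S_i.$$
If $i=e$, this follows from $a_e\in\ell$. Otherwise (ii) gives $a_i,b_i\in\sg{a,b}$, and the coefficients of $b$ are at most $r_i$. Cramer's rule then gives $|T(a)|\leq2r_iS_i$, and the claim follows.

Let $j$ be the least index in $[i,m]$ with $\beta_j<N\beta$, or $j=m$ if there is none. If $j>i$ then $N\leq r_j$, so $N\leq4r_j^2$ in all cases. The form $h=T-\theta L$ vanishes on $\ell$, and we claim that
$$|h(b_m)|\leq S_j+|\theta|\beta_i.$$
This is clear if $j=m$. Otherwise, by (i), the numbers $h(a_j)$ and $h(b_j)$ are integer multiples of $h(b_m)$, and they are not both zero.

It follows that $\tau_k\leq S_j+4r_i^2S_i$ on $[m,n]$. Therefore
$$S_{n+1}\leq S_m+4r_j^2S_j+16r_i^4S_i\leq21Z_m/\pi_n^4.\qedhere$$
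\end{proof}

\begin{lem}\label{l quasi}
If $\alpha_{n_0}=0$, then $S_{n_1}\leq S_{n_0}U^{\frac12\log U+C}$.
\end{lem}
\begin{proof}
Put $W=S_{n_0}$, so that $0<T(a_k)\leq W$ for $k\geq n_0$. The blocks cut $[n_0,n_1)$ into $J=O(\log U)$ intervals. Let the $j$th start at time $m_j$ and have length $N_j$. On it, $\beta_k$ has a constant value $h_j$ and $T(b_k)$ is non-increasing. Put $h_0=U^2$, $m_{J+1}=n_1$, and
$$R_j=S_{m_j}+UW,\qquad Y_j=\sum_{i=1}^jR_ih_{i-1},\qquad E_j=\sum_{m_j\leq k<m_{j+1}}\max(T(b_k),0).$$

Let $k=m_j+d-1$ with $1\leq d\leq N_j$. Let $i$ be the least index in $[1,j]$ with $h_i<dh_j$, or $i=j$ if there is none. Then $T(b_k)\leq R_i$. This is clear if $i=j$. If $i<j$, then (i) applied to $b_{m_i}$ gives $T(b_{m_i})\geq pT(b_k)$ for some $p\geq1$. Also $d\leq h_{i-1}/h_j$, so each $i$ occurs for at most $h_{i-1}/h_j$ values of $d$. Thus $E_jh_j\leq Y_j$.

The minimum of $T$ on $\xi_k$ drops by at most $W+\max(T(b_k),0)$ at each step. So $\tau_k\leq R_j+E_j$ on the $j$th interval. Hence $R_{j+1}h_j\leq(1+2N_j)Y_j$ and $Y_{j+1}\leq4N_jY_j$. We obtain
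$$S_{n_1}\leq WU^C\prod_jN_j.$$

The factors with $N_j\leq h_{j-1}/h_j$ have product at most $U^2$. For any other $j$, (i) shows that $h_j$ divides $h_{j-1}$, so $h_j\leq h_{j-1}/2$. Moreover $N_j\leq U/h_j$. Indeed, otherwise (i) shows that $h_j$ divides all values of $L$, so that $h_j=1$ and $N_j>U$, which is false. Hence these factors have product at most
$$\prod_{0\leq s\leq\log U}\frac U{2^s}\leq2^{(\log U+1)^2/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of theorem \ref{t general}, (1)]
The upper bound follows from lemmas \ref{l scheme}, \ref{l poly} and \ref{l quasi}.

For the lower bound, let $w$ be the largest even integer with $w\leq V$, and let $J$ be the largest integer with $J2^{J+1}\leq U$. For $0\leq j\leq J$ put
$$w_j=2^{j(j+1)/2}w,\qquad g_j=(-w_j,2^{J-j}),\qquad e_j=\Big(0,\sum_{i=1}^j(2^{i+1}-1)2^{J-i}\Big).$$
Let $a=(2,0)$, $e_{J+1}=e_J+(1,1)$, and
$$G_j=\sg{a,\ g_j,\ e_{j+1}-e_j,\ \ldots,\ e_{J+1}-e_j}.$$
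The generators of $G_0$ lie in $[-V,V]\times[0,U]$.

Apply (M1) to $G_{j-1}$ with the pair $\{a,g_{j-1}\}$, a total of $2^j-1$ times. The first entry becomes $y=((2^j-1)w_{j-1},2^{J-j})$. Then (M2) gives type
$$(a,y\mid g_j,e_{j+1}-e_j,\ldots,e_{J+1}-e_j).$$
Since $y-a\in\sg{a,g_j}$, this semigroup is exactly $G_j$.

We arrive at $G_J=\sg{(2,0),(-w_J,1),(1,1)}$. It generates the group $\Z^2$, and hence so does $G_0$. The next move (M1) gives the entry $(w_J+1,0)$. After $w_J/2$ further moves this entry is $(1,0)$, and the pair changes. All these semigroups are lexicographically non-negative. So the branch needs more than $w_J/2$ steps. As $J=\log U-O(\log\log U)$, this is the stated bound.
\end{proof}

\begin{rem}\label{r final}
The two generators of the final smooth semigroup satisfy $|T|\leq V^2U^{\frac12\log U+C}$.
\end{rem}
\begin{proof}
If $\Gamma_{n_0}$ is smooth, use lemma \ref{l poly}. Otherwise let $T'=T-T(b_{n_1})L$. Then $|T'|\leq(U+1)S_{n_1}$ on $\xi_{n_1}$, and $T'(b_k)\leq0$ for $k\geq n_1$. So the minimum of $T'$ on $\xi_k$ drops by at most $T(a_k)\leq S_{n_0}$ at each step. At most $S_{n_1}+U$ steps remain.
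\end{proof}

\section{\large Local uniformization}

We now return to valuations and prove the two remaining statements.

Let $\nu$ be centered on $X=\operatorname{Spec}\C[\Gamma]$. Order $\Z^2$ by $\gamma\mapsto\nu(x^\gamma)$, breaking ties by an order with $\Gamma\geq0$. Along the resulting branch, $\C[\Gamma_n]$ lies in the valuation ring. So this chart contains the center of $\nu$ on the $n$th Nash modification. If $\nu$ has irrational slope $\lambda$, the order is given by $\pm L_\lambda$, where $L_\lambda(x,y)=x+\lambda y$. The center is then the torus-fixed point of the chart, and it is non-singular exactly when $\Gamma_n$ is smooth.

\begin{proof}[Proof of theorem \ref{t general}, (2)]
If $\nu$ does not have irrational slope, this is Duarte's theorem. Otherwise we may assume $L_\lambda>0$ on $\xi$, after replacing $\xi$ by $-\xi$ if necessary.

Take one of the given fractions $p/q$, in lowest terms and with $q$ large. The form $L=qx+py$ is positive on $\xi$. Complete it to a basis $T,L$ of the integral linear forms, with coefficients $O(q)$. In these coordinates we may take $U,V=O(q)$. We have
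$$qL_\lambda=(1+\delta_1)L+\delta_2T,\qquad|\delta_1|,|\delta_2|=O(q^{2-c\log q}),$$
and we choose the sign of $T$ so that $\delta_2>0$.

By remark \ref{r final}, the lexicographic branch ends at a smooth semigroup whose two generators satisfy $|T|\leq q^{\frac12\log q+O(1)}$. Each of them has either $L\geq1$, or $L=0$ and $T>0$. Since $c>\frac12$, the form $L_\lambda$ is positive on both when $q$ is large. By lemma \ref{l order}, this branch is the branch of $\nu$.
\end{proof}

For theorem \ref{t dim}, say that $\Gamma$ has \emph{form} $(A,M)$ if it has type $(a,b\mid e,c)$ with
$$b+2e=Aa,\qquad2c=Ma,$$
where $A\geq3$ and $M\geq1$ are odd. Such a semigroup lies in the cone spanned by $b-a$ and $e$, so it is pointed. An example is
$$\Gamma_{A,M}=\sg{(2,0),(0,2),(A,-1),(M,0)}.$$

\begin{lem}\label{l round}
Let $t\geq2$ and $q=6t-1$. Suppose that $A=3P+2t$, where $P>2q$ is prime to $2q$. Put
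$$K=M-2n(P,2q)-6,\qquad B=P-8t,$$
$$A'=K(3B+4)-2,\qquad M'=P-6-(K+1)q.$$
If $K\geq1$ and $M'\geq1$, a branch leads from any semigroup of form $(A,M)$ to one of form $(A',M')$.
\end{lem}
\begin{proof}
Note that $K$, $B$, $A'$ and $M'$ are odd. Lemma \ref{l euclid} leads to type $(a,x\mid y,\frac{K+6}2a)$ with $Px+2qy=Aa$. Put $v=x-3a$, so that $2ta=Pv+2qy$. Since $a\nparallel y$, we can choose linear coordinates on $\Q^2$ in which
$$v=(2,0),\qquad y=(B,2t),\qquad\text{and then}\qquad a=(6B+8,2q).$$
In these coordinates $\det(y\ a)=-2P$, $\det(y\ v)=-4t$ and $\det(v\ a)=4q$.

Since $y$ is parallel to none of $2a+v$, $a+v$, $v$, we may apply (M3), (M1) and (M2) in turn. They give the types
$$(y,a\mid y+v+a,\tfrac{K+4}2a),\qquad(y,a\mid y+v,\tfrac{K+2}2a),\qquad(y,y+v\mid y_1,\tfrac K2a+y_1),$$
where $y_i=a-i(y+v)$.

As $P$ and $K$ are odd, none of the determinants
$$\det(y\ \ y_i),\qquad\det(y\ \ \tfrac K2a+y_i),\qquad\det(y+v\ \ a-iy)$$
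is divisible by 4, for any integer $i$. In particular they are nonzero. So four moves (M1) lead to type $(y,y+v\mid y_5,\frac K2a+y_5)$. This semigroup contains $y_5+v=y_4-y$ and $y_5+2v=y_3-2y$. The vector $y_5=(B-2,2t-2)$ is parallel to none of $v,y,a$. So (M4) applies, and gives
$$\sg{v,\ y-y_5-v,\ \tfrac K2a-v,\ y_5}=\sg{(2,0),\ (0,2),\ (A',Kq),\ (B-2,2t-2)}.$$

Finally, apply (M1) with the pair $\{(2,0),(0,2)\}$, a total of $(Kq+1)/2$ times. The third generator becomes $(A',-1)$. The fourth reaches the axis after $t-1$ moves, and ends at $(M',0)$. This is form $(A',M')$. It is pointed, so the steps form a branch.
\end{proof}

\begin{proof}[Proof of theorem \ref{t dim}]
Suppose that $M$ is large and $M^{4/3}\leq A\leq M^{9/5}$. Consider the primes $q=\kappa A/M$ with $\frac25\leq\kappa\leq\frac12$ such that $q\equiv3A-1\pmod 9$ and $q\nmid3A-1$. The last condition excludes a bounded number of primes. By the prime number theorem for progressions, at least $M^{1/4}$ remain.

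For each of them, $t=(q+1)/6$ and $P=(3A-1-q)/9$ are integers, $A=3P+2t$, and $P>2q$ is prime to $2q$. Since $q=o(M)$, we have
$$K=\big(1-\tfrac1{3\kappa}+o(1)\big)M,\qquad A'=(1+o(1))KA,\qquad M'=\big(\tfrac23-\kappa+o(1)\big)A.$$
So lemma \ref{l round} applies, with $A'\asymp AM$ and $M'\asymp A$. The map $\theta\mapsto1+1/\theta$ sends $[\frac43,\frac95]$ into its interior, so $(A',M')$ again satisfies our assumptions.

Different primes give branches that separate during the steps of lemma \ref{l euclid}. Indeed, if one of these sequences of steps were an initial part of another, we would have $P\leq\tilde P$ and $q\leq\tilde q$, whereas $9P+q=9\tilde P+\tilde q$.

Starting from $\Gamma_{A,M}$, we obtain an infinite tree of singular semigroups. Let $(A_k,M_k)$ be the form of a node at level $k$. Along any path $M_{k+2}\asymp M_{k+1}M_k$. So $\log A_k$ and $\log M_k$ are of order $\varphi^k$, uniformly in the path, where $\varphi$ is the golden ratio.

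To each node attach the open interval of those $\lambda$ for which $L_\lambda$ is positive on its nonzero elements. These intervals are bounded and nested. By lemma \ref{l order}, those of the same level are disjoint.

In the coordinates of lemma \ref{l round}, the old vectors $a,b$ have integer entries $O(A^2)$. By Cramer's rule, the new ones are combinations of the old ones with coefficients $O(A^2)$. Hence at level $k$ the vectors $b-a$ and $e$ have size $\exp O(\varphi^k)$ in $\Z^2$. The interval of the node contains the nonempty interval on which $L_\lambda$ is positive on these two vectors. So its length is at least $\delta_k=\exp(-C\varphi^k)$, where $C$ depends only on the root.

Along an infinite path, the closures of the intervals have a common point $\lambda$. By part (1) of theorem \ref{t general}, every such point is irrational. So it is unique, it lies in the open intervals, and the monomial valuation with $\nu(x_1)=1$, $\nu(x_2)=\lambda$ is never uniformized.

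Choosing a child uniformly at each node defines a probability measure on these slopes. An interval of level $k\geq1$ has mass at most $\exp(-c\varphi^k)$, for some $c>0$. An arbitrary interval $I$ with $\delta_{k+1}\leq|I|<\delta_k$ meets at most two intervals of level $k$. So its mass is at most $2|I|^{c/(C\varphi)}$. By the mass distribution principle, the Hausdorff dimension is at least $c/(C\varphi)>0$.
\end{proof}

\end{document}
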